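\documentclass[a4paper,11pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\numberwithin{equation}{section}
\def\bE{\mathbb{E}}
\def\bR{\mathbb{R}}
\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}
\def\cL{\mathcal{L}}
\def\cQ{\mathcal{Q}}
\def\cH{\mathcal{H}}
\def\eps{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Cov}{Cov}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}
\title{Solving the SK Model in Subexponential Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the Sherrington-Kirkpatrick model can be solved in subexponential time on both sides of the de Almeida-Thouless line. For every external field and every $\eps>0$, a deterministic algorithm with running time $e^{\eps N}$ finds the exact ground state with overwhelming probability. At every positive temperature, a randomized algorithm with the same running time samples the Gibbs measure with vanishing total variation error and computes the partition function with vanishing relative error. Both algorithms continue Bolthausen's iterative solution of the TAP equations into a list that approximates all relevant near maximizers of the TAP functional. The key step is that every near maximizer has ancestors at all smaller radii in the support of the Parisi measure, which is an interval by recent work of Lopatto.
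\end{abstract}

\section{Introduction}

Let $G$ be a symmetric $N\times N$ matrix whose entries $G_{ij}$, $i\le j$, are independent centered Gaussians of variance $(1+\delta_{ij})/N$, and let $h\ge0$. In the Sherrington-Kirkpatrick (SK) model \cite{SK}, a configuration $\sigma\in\{-1,1\}^N$ has energy per spin
\begin{equation}
\cE(\sigma)=\frac1{2N}\sum_{i,j=1}^NG_{ij}\sigma_i\sigma_j+\frac hN\sum_{i=1}^N\sigma_i.
\end{equation}
A ground state is a maximizer of $\cE$. At inverse temperature $\beta<\infty$, the partition function and the Gibbs measure are
\[
Z_N=\sum_\sigma e^{\beta N\cE(\sigma)},\qquad \mu_N(\sigma)=Z_N^{-1}e^{\beta N\cE(\sigma)}.
\]

The limit of $N^{-1}\log Z_N$ is given by the Parisi formula \cite{Gue,Tal}. At high temperature there is also a constructive approach. Bolthausen \cite{Bolt1} built a solution of the TAP equations \cite{TAP} by an iteration that converges up to the de Almeida-Thouless (AT) line \cite{AT}. Conditioning on this iteration yields the replica symmetric formula for small $\beta$ \cite{Bolt2} and, as Brennecke and Yau showed, in a large part of the high temperature phase \cite{BY}. The phase diagram has since been settled. Replica symmetry holds exactly up to the AT line \cite{Ton,Lop1}, and beyond it the Parisi measure is supported on an interval \cite{Lop2,Lop3}. In that phase no single TAP solution describes the model. This raises the question whether the states of the system can still be constructed from the disorder, and whether this can be done accurately enough to recover the ground state and the Gibbs measure themselves.

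The known algorithms for the low temperature phase are approximate. Following an idea of Subag \cite{Sub2}, Montanari \cite{Mon} found in polynomial time a configuration whose energy is within any fixed tolerance of the maximum; see \cite{AMS1,Sel1} for extensions. This assumed the absence of an overlap gap, which for $h=0$ is now a theorem \cite{Lop2,HBC}. Such algorithms produce some near optimal configuration, with no guarantee that it is close to the ground state. The rigorous bounds that we know for the exact problem are exponential. For instance, branch and bound takes time $2^{0.451N}$, and its quantum version takes time $2^{0.226N}$ \cite{Mno}.

Efficient sampling is known at high temperature \cite{AMS2,Cel,DHMR,OAI1}. For $h=0$ and $\beta>1$, algorithms that are stable under perturbations of $G$ cannot sample $\mu_N$ \cite{AMS2}, and for large $\beta$ the mixing time of Glauber dynamics is exponential \cite{Sel2}. The closest positive result is \cite{OAI2}: for $h=0$, Glauber dynamics mixes in time $\exp(N^{1-c})$ if it is started from a sample of $\mu_N$. It presupposes such a sample.

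We prove that exponential time is never needed.

\begin{theorem}\label{thm:gs}
For all $h\ge0$ and $\eps>0$, there are $\theta,c>0$ and a deterministic algorithm with input $G$ such that the following holds for large $N$. The algorithm runs in time $e^{\eps N}$ and, with probability at least $1-e^{-cN}$, it lists all $\sigma\in\{-1,1\}^N$ with $\cE(\sigma)\ge\max\cE-\theta$. In particular, it finds the exact ground state.
\end{theorem}

\begin{theorem}\label{thm:gibbs}
For all $\beta\in(0,\infty)$, $h\ge0$ and $\eps>0$, there is a randomized algorithm with input $G$ that runs in time $e^{\eps N}$ for large $N$ and returns a number $\widehat Z_N$ and a configuration whose law given $G$, denoted by $\widehat\mu_N$, satisfies
\[
\lim_{N\to\infty}\bE\, d_{\rm TV}(\widehat\mu_N,\mu_N)=0,\qquad \lim_{N\to\infty}\bE\big|\widehat Z_N/Z_N-1\big|=0.
\]
\end{theorem}

\noindent\emph{Remarks:}
\begin{itemize}
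\item[1)] The main external input is the connectedness of the support of the Parisi measure, proved in the preprints \cite{Lop2,Lop3}. We state what we use in Proposition \ref{prop:parisi}.
\item[2)] The algorithms depend on $\eps$, and we obtain no explicit rate such as $\exp(N^{1-c})$. They do not certify that their output is optimal, a task that is conjectured to be hard \cite{BKW}.
\end{itemize}

Let us outline the argument. We work with the generalized TAP functional $\cF$ of \cite{CPS} on $[-1,1]^N$, evaluated at the Parisi measure. Let $[q_-,q_+]$ be the support of this measure, with $q_+=1$ at zero temperature, and write $S_t$ for the set of near maximizers of $\cF$ with $N^{-1}\sum_im_i^2\approx t$. The proof rests on four facts.
\begin{itemize}
\item[(i)] $S_{q_-}$ is essentially a single point, and Bolthausen's iteration finds it.
\item[(ii)] For $q_-\le t<t'\le q_+$, \emph{every} point of $S_{t'}$ lies within distance about $\sqrt{t'-t}$ of $S_t$.
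\item[(iii)] Each $S_t$ is covered by $e^{o(N)}$ small balls.
\item[(iv)] All approximate solutions of the TAP equations in a ball of radius $\eta$ can be located, to any fixed accuracy, in time $\exp(C\eta^{1/4}N)$.
\end{itemize}
We increase $t$ in small steps and maintain a list that approximates $S_t$. By (ii), the next set lies close to the current list. We search for it using (iv), and we prune the result using (iii). Pruning prevents the costs of the steps from multiplying. At zero temperature the list ends next to the ground state. At positive temperature it ends at the pure states, and we continue it along the stochastic localization process to obtain a proposal for importance sampling.

The main new steps are (ii) and (iv). Ancestors of Gibbs states, and the uniform concentration behind Lemma \ref{lm:band}, come from \cite{Sub1,CPS}; see \cite{Pei} for recent results on near maximizers of the TAP functional. To reach every near maximizer, we run Guerra's interpolation on the set of configurations that have no ancestor, using only a small independent part of the disorder. Fact (iv) comes from a Wegner estimate, which shows that the linearized TAP equations have few soft directions. The use of Bolthausen's iteration as a starting point is borrowed from \cite{Sel1}, and sampling by stochastic localization from \cite{AMS2}.

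Sections \ref{sec:not} and \ref{sec:parisi} fix the notation and collect what we need about the Parisi solution. Section \ref{sec:tap} studies the near maximizers of $\cF$, and Section \ref{sec:follow} shows how to list them. The two theorems are proved in Sections \ref{sec:gs} and \ref{sec:gibbs}.

\section{Notation}\label{sec:not}

For $x,y\in\bR^N$ we set $\ip xy=N^{-1}\sum_ix_iy_i$ and $\|x\|^2=\ip xx$. Scalar functions act on vectors componentwise, and scalars are identified with constant vectors. Let $\cQ=[-1,1]^N$ and
\[
H(x)=\tfrac12\ip x{Gx},\qquad \cE(x)=H(x)+\ip hx,\qquad\text{so that}\qquad \bE H(x)H(y)=\frac{\ip xy^2}{2N}.
\]
The letter $Z$ denotes a standard Gaussian number or vector, and $W$ a standard Brownian motion. Both are independent of $G$, and $E$ is the expectation over them.

An event holds \emph{with overwhelming probability} (w.o.p.) if its probability is at least $1-e^{-cN}$ for large $N$, where $c>0$ may depend on all fixed parameters. We tacitly include $\|G\|_{\rm op}\le3$ in such events. By Gaussian concentration, a function of $G$ that is $O(1)$-Lipschitz in the operator norm is w.o.p.\ within any fixed distance of its mean.

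For $1/\delta\in\mathbb N$, let $\Gamma_\delta=\cQ\cap(\delta\mathbb Z)^N$, so that $|\Gamma_\delta|\le(3/\delta)^N$. We write $o_\delta(1)$ for errors that vanish as $\delta\to0$, uniformly in large $N$, when all previously chosen parameters are fixed.

For a finitely supported probability measure $\rho$ on $\cQ$, let $m_\rho$ be its mean, $\Ent(\rho)$ its entropy and
\[
D(\rho)=\iint\ip{a-m_\rho}{a'-m_\rho}^2\,d\rho(a)d\rho(a').
\]
This is the squared Hilbert-Schmidt norm of the normalized covariance. For every $t\in\bR$,
\begin{equation}\label{eq:D}
\int\ip{a-m_\rho}{m_\rho}^2d\rho\le\sqrt{D(\rho)},\qquad
D(\rho)+(\|m_\rho\|^2-t)^2\le\iint(\ip a{a'}-t)^2d\rho\,d\rho.
\end{equation}

Running time counts elementary operations on real numbers. Our algorithms use finitely many constants and finitely many fixed functions of one or two variables, which depend on $(\beta,h,\eps)$. These are needed only to an accuracy independent of $N$, so they can be stored in the program.

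\section{The Parisi Solution and Guerra's Interpolation}\label{sec:parisi}

Let $\beta\in(0,\infty]$. For a nondecreasing integrable function $\gamma:[0,1)\to[0,\beta]$, let $\Phi$ solve
\begin{equation}\label{eq:pde}
\partial_t\Phi+\tfrac12\Phi''+\tfrac12\gamma(t)\big((\Phi')^2-t\big)=0,\qquad \Phi(1,x)=\beta^{-1}\log2\cosh\beta x,
\end{equation}
where primes denote $x$-derivatives and $\Phi(1,x)=|x|$ if $\beta=\infty$. With this normalization, $\Phi(0,h)$ is the Parisi functional of $\gamma$. Define
\[
dX_t=\gamma(t)\Phi'(t,X_t)dt+dW_t,\quad X_0=h,\qquad f(t)=E\,\Phi'(t,X_t)^2.
\]
We use the following standard facts; see \cite{AC1,AC2,JT} for $\beta<\infty$ and \cite{AC3,CHL,AMS1} for $\beta=\infty$. The function $\Phi(t,\cdot)$ is even and convex with $|\Phi'|\le1$. Its derivatives of positive order are bounded on $[0,T]\times\bR$ for each $T<1$. If $\beta<\infty$, this includes $T=1$, and $0<\Phi''\le\beta$. The process $\Phi'(t,X_t)$ is a martingale, and $f'(t)=E\,\Phi''(t,X_t)^2$. One has
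\[
\Phi(t,x)=\sup_{|v|\le1}E\Big[\Phi\Big(1,x+\int_t^1\gamma v\,du+W_1-W_t\Big)-\frac12\int_t^1\gamma(u)(v_u^2+u)\,du\Big],
\]
with the supremum over adapted controls. Hence $\Phi$ is Lipschitz in $\gamma\in L^1$ and in the terminal condition, and
\begin{equation}\label{eq:abs}
0\le\Phi(t,x)-|x|\le\sqrt{1-t}+\frac{\log2}\beta+\frac12\int_t^1(1-u)\gamma(u)\,du.
\end{equation}
Finally, let $\Phi_s$ solve \eqref{eq:pde} on $[0,t']$ with coefficient $\gamma+s1_{[t,t')}$ and terminal condition $\Phi(t',\cdot)$. Then, as $s\downarrow0$,
\begin{equation}\label{eq:var}
\Phi_s(0,h)=\Phi(0,h)+\frac s2\int_t^{t'}(f(u)-u)\,du+o(s).
\end{equation}
(For $\beta=\infty$ and $t'=1$, use this formula on $[t,1-\delta]$ and the Lipschitz bound on $[1-\delta,1]$.)

\begin{prop}\label{prop:parisi}
Let $\beta<\infty$, let $\gamma$ minimize $\Phi(0,h)$, and let $F$ be the minimum. Then $(\beta N)^{-1}\bE\log Z_N\to F$. There are $0\le q_-\le q_+<1$, with $q_-=0$ exactly when $h=0$, such that $\gamma=0$ on $[0,q_-)$, $\gamma<\beta$ on $[0,q_+)$, $\gamma=\beta$ on $(q_+,1)$ and
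\begin{equation}\label{eq:contact}
f(t)=t\ \text{ on }[q_-,q_+],\qquad f'\le1\ \text{ on }[0,q_+].
\end{equation}
\end{prop}

The first claim is the Parisi formula \cite{Gue,Tal}. The support of $d\gamma$ is an interval $[q_-,q_+]$ by \cite[Theorem 1.1]{Lop2} for $h=0$, $\beta>1$, and by \cite[Theorem 1.1]{Lop3} for $h>0$. It is $\{0\}$ for $h=0$, $\beta\le1$. On the support, $f(t)=t$ and $f'(t)\le1$ by optimality \cite{AC1,JT}. On $[0,q_-]$, the function $f'$ is nondecreasing because $\gamma=0$ there.

\begin{lemma}\label{lm:zero}
Let $\beta=\infty$ and set $q_+=1$. There are $\gamma$ and $q_-\in[0,1)$, with $q_-=0$ exactly when $h=0$, such that $\gamma=0$ on $[0,q_-)$, \eqref{eq:contact} holds for $t<1$, and $\bE\max_\sigma\cE(\sigma)\to F:=\Phi(0,h)$.
\end{lemma}
\begin{proof}
For finite $\beta$, It\^o's formula and \eqref{eq:contact} give
\[
E\,\Phi''(q_-,X_{q_-})=\beta(1-f(1))+\int_{q_-}^1\gamma f'=\int_0^1\gamma.
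\]
The left side is at most $f'(q_-)^{1/2}\le1$. Thus $\int\gamma\le1$ and $1-q_+\le1/\beta$. Choose $\beta_n\to\infty$ such that the minimizers converge almost everywhere to some $\gamma$ and the lower endpoints converge to some $q_-$. By \eqref{eq:abs} and the Lipschitz bounds, $\Phi_n\to\Phi$ uniformly on $[0,T]\times\bR$ for each $T<1$. This identifies $F$, since $(\beta N)^{-1}\log Z_N$ is within $\beta^{-1}\log2$ of $\max\cE$.

By convexity, $\Phi_n'\to\Phi'$ uniformly on the same sets. Gronwall's lemma gives $f_n\to f$, and \eqref{eq:contact} passes to the limit. If $q_-=1$, then $\gamma=0$ and $f'(t)\to\infty$ as $t\to1$, a contradiction. If $h=0$, then $q_-=0$ as a limit of zeros. If $h>0$, then $f(0)>0$ and so $q_->0$.
\end{proof}

From now on, $\gamma,\Phi,F,q_\pm$ are those of Proposition \ref{prop:parisi} or Lemma \ref{lm:zero}. For $|a|\le1$ let $\Phi^*(t,a)=\sup_x(ax-\Phi(t,x))$. We define the TAP functional and its sets of near maximizers by
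\begin{equation}
\begin{split}
\cF(m)&=\cE(m)-\ip1{\Phi^*(\|m\|^2,m)},\qquad m\in\cQ,\\
S_t(\theta)&=\big\{m\in\cQ:\ \cF(m)\ge F-\theta,\ |\|m\|^2-t|\le\theta\big\}.
\end{split}
\end{equation}
By \eqref{eq:pde} and \eqref{eq:abs}, $\Phi^*$ is continuous on $[0,1]\times[-1,1]$. Thus, if $\|G\|_{\rm op}\le3$, then $\cF$ is bounded and uniformly continuous on $\cQ$, with a bound and a modulus independent of $N$. For $\beta=\infty$ we have $\cF=\cE$ on $\{-1,1\}^N$.

We need Guerra's interpolation \cite{Gue} on an arbitrary finite set $A\subset\cQ$. Let $0\le t_0\le\dots\le t_k\le1$ and $0=\gamma_0\le\gamma_1\le\dots\le\gamma_{k+1}=B$, and let $\hat\gamma=\gamma_j$ on $[t_{j-1},t_j)$. Let $w:A\to\bR$, let $r\in(0,1]$, and let $\cH$ be a centered Gaussian process on $A$. Assume that for $a,a'\in A$,
\begin{equation}\label{eq:cov}
\|a\|^2=t_k+O(\delta),\qquad 2N\,\bE\cH(a)\cH(a')=(\ip a{a'}-t_0)^2+O(\delta).
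\end{equation}
For $\xi\in[0,1]$ and $z\in\bR^N$, set
\begin{align*}
V_k(z)&=\frac1{BN}\log\sum_{a\in A}\exp BN\Big(w(a)+\sqrt{r\xi}\,\cH(a)+\sqrt{r(1-\xi)}\,\ip za\Big),\\
V_{j-1}(z)&=\frac1{\gamma_jN}\log E\exp\Big(\gamma_jN\,V_j\big(z+\sqrt{t_j-t_{j-1}}\,Z\big)\Big),\\
g(\xi)&=\bE V_0(0)-\frac{r(1-\xi)}2\int_{t_0}^{t_k}u\hat\gamma(u)\,du,
\end{align*}
with a plain expectation if $\gamma_j=0$. Given $\cH$, put $z_0=0$ and draw $z_j$ from the law of $z_{j-1}+\sqrt{t_j-t_{j-1}}Z$, reweighted by $\exp(\gamma_jNV_j)$. Then draw $a$ from the Gibbs weights in $V_k(z_k)$. Let $\rho_j$ be the conditional law of $a$ given $\cH$ and $z_j$.

\begin{lemma}\label{lm:guerra}
For $\xi\in(0,1)$,
\[
g'(\xi)=-\frac r4\sum_{j=0}^k(\gamma_{j+1}-\gamma_j)\,\bE\iint(\ip a{a'}-t_j)^2d\rho_jd\rho_j+O(B\delta).
\]
Moreover, $\bE\|z_k\|\le1+\int\hat\gamma$.
\end{lemma}
\begin{proof}
Let $c_j(a,a')=N\bE\cH(a)\cH(a')-(t_j-t_0)\ip a{a'}$. As in \cite{Gue}, Gaussian integration by parts gives
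\[
\frac d{d\xi}\bE V_0(0)=\frac r2\Big[B\,\bE\,c_k(a,a)-\sum_{j=0}^k(\gamma_{j+1}-\gamma_j)\,\bE\iint c_j\,d\rho_jd\rho_j\Big].
\]
By \eqref{eq:cov}, $2c_j=(\ip a{a'}-t_j)^2+t_0^2-t_j^2+O(\delta)$, and summation by parts proves the formula. The chain $(z_j)$ is the skeleton of a Brownian motion whose drift is $\hat\gamma N$ times the gradient of the continuous time interpolation of the $V_j$. Each coordinate of this drift is at most $\hat\gamma$ in absolute value, which gives the second claim.
\end{proof}

Unless stated otherwise, we take $A\subset\Gamma_\delta$ and $B=\delta^{-1/2}$, and we let $\hat\gamma\le B$ tend to $\gamma$ in $L^1$ as $\delta\to0$. Then $B\delta\to0$, and $V_k$ differs from the corresponding maximum by $o_\delta(1)$.

Let $r=1$, $t_0=t$, $t_k=t'$ and $w(a)=\ip xa-\ip1{\Phi^*(t',a)}$ for some $x\in\bR^N$. At $\xi=0$ we have $V_k(z)\le\ip1{\Phi(t',x+z)}+o_\delta(1)$, and the recursion solves \eqref{eq:pde} with coefficient $\hat\gamma$ in each coordinate. Therefore
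\begin{equation}\label{eq:gb}
\bE\frac1{BN}\log\sum_{a\in A}e^{BN(w(a)+\cH(a))}\le\ip1{\Phi(t,x)}+o_\delta(1).
\end{equation}
For $\beta<\infty$, the same bound holds with $t'=1$, $A\subset\{-1,1\}^N$, $B=\beta$ and $w(a)=\ip xa$.

\section{Near Maximizers of the TAP Functional}\label{sec:tap}

Set $K_0=\beta$ if $\beta<\infty$ and $K_0=\sup\Phi''(0,\cdot)$ otherwise. We call a pair $(z,\ell)\in\bR^N\times\bR$ \emph{$\theta$-regular} if
\begin{equation}\label{eq:reg}
E\max_{m\in\cQ}\big(\cF(m)+\ip{z+sZ}m\big)\le\ell+K_0s^2+\theta\qquad\text{for all }s\in[0,1].
\end{equation}
This property will imply that there are few near maximizers.

\begin{lemma}\label{lm:reg}
For every $\theta>0$, the pair $(0,F)$ is $\theta$-regular w.o.p.
\end{lemma}
\begin{proof}
Split $\Gamma_\delta$ into $O(1/\delta)$ shells $|\|a\|^2-u|\le\delta$. On each shell apply \eqref{eq:gb} with $\cH=H$, $t=0$, $t'=u$ and $x=h+sZ$. The expected maximum of $\cF+\ip{sZ}\cdot$ over the shell is then at most
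\[
E\,\Phi(0,h+sZ)+o_\delta(1)\le F+K_0s^2+o_\delta(1).
\]
By concentration in $(G,Z)$ and by continuity, the same bound holds for the expected maximum over $\cQ$. The left side of \eqref{eq:reg} is Lipschitz in $G$ and in $s$, so concentration on a finite grid of values of $s$ concludes the proof.
\end{proof}

The next lemma is a version of the TAP upper bound of \cite{Sub1,CPS}.

\begin{lemma}\label{lm:band}
For $t'\in(0,1]$ and $\theta>0$, there is $\delta_1>0$ such that w.o.p.\ the following holds for all finitely supported $\rho$ with $D(\rho)\le\delta_1$.
\begin{itemize}
\item[a)] If $|\|a\|^2-t'|\le\delta_1$ on the support of $\rho$, then $\cF(m_\rho)\ge\int\cF\,d\rho-\theta$.
\item[b)] If $\beta<\infty$ and $\rho$ lives on $\{-1,1\}^N$, then $\cF(m_\rho)\ge\int\cE\,d\rho+\Ent(\rho)/(\beta N)-\theta$.
\end{itemize}
\end{lemma}
\begin{proof}
In case a), let $\Lambda(a)=\ip1{\Phi^*(t',a)}$ and $B=\delta^{-1/2}$. In case b), let $\Lambda=0$, $B=\beta$ and $t'=1$. For $m\in\Gamma_\delta$, let $A(m)$ consist of the $a\in\Gamma_\delta$ (in case b), of the $a\in\{-1,1\}^N$) with
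\[
|\|a\|^2-t'|\le C\delta,\qquad|\ip{a-m}m|\le C\delta.
\]
Let $\mathcal R(m)$ be the set of probability measures on $A(m)$ with $\|m_\rho-m\|\le C\delta$ and $\iint\ip{a-m}{a'-m}^2d\rho\,d\rho\le C\delta$. Take $\delta_1$ much smaller than $\delta$. By \eqref{eq:D}, we can condition $\rho$ on an event of probability close to one and round its support to $\Gamma_\delta$, so that $\rho\in\mathcal R(m)$ for some $m$. This changes both sides of the claims by $o_\delta(1)$.

Since $H$ is quadratic, $\int H\,d\rho=H(m_\rho)+\int H(a-m)\,d\rho+O(\delta)$. With $t=\min(\|m\|^2,t')$, it therefore suffices to show that w.o.p., for all $m$ with $\mathcal R(m)\ne\emptyset$,
\[
U_m:=\sup_{\rho\in\mathcal R(m)}\Big\{\int\big(H(a-m)-\Lambda(a)\big)d\rho+\frac{\Ent(\rho)}{BN}\Big\}\le-\ip1{\Phi^*(t,m)}+\frac\theta2.
\]
By Dini's theorem, there is $x\in\bR^N$, with entries bounded in terms of $\theta$ only, such that $\Phi(t,x_i)-x_im_i\le-\Phi^*(t,m_i)+\theta/8$ for all $i$. Adding $\ip x{a-m}$ to the integrand changes $U_m$ by $O(\delta)$. The process $\cH(a)=H(a-m)$ satisfies \eqref{eq:cov} on $A(m)$ with $t_0=t$. The Gibbs variational principle and \eqref{eq:gb} thus give
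\[
\bE U_m\le-\ip1{\Phi^*(t,m)}+\theta/8+o_\delta(1).
\]
Each Gaussian variable in the supremum has variance at most $C\delta/N$. Hence $U_m\le\bE U_m+\theta/4$ except with probability $\exp(-\theta^2N/(C'\delta))$. For small $\delta$, this survives a union bound over $m\in\Gamma_\delta$.
\end{proof}

We can now prove that every near maximizer has ancestors.

\begin{prop}\label{prop:anc}
Let $q_-\le t<t'\le q_+$ and $\theta>0$. There is $\theta'>0$ such that w.o.p., for every $m'\in S_{t'}(\theta')$, there is $m\in S_t(\theta)$ with $\|m-m'\|^2\le t'-t+\theta$.
\end{prop}
\begin{proof}
We choose $r,s,\delta,\theta'>0$ in this order, each small in terms of $\theta$ and the preceding ones. Write $G=\sqrt{1-r}\,G'+\sqrt r\,G''$ with independent copies $G',G''$ of $G$, and mark objects built from them by primes. When both have norm at most $3$, we have $|\cF-\cF'|\le3\sqrt r$ on $\cQ$. Let $\Gamma=\{a\in\Gamma_\delta:|\|a\|^2-t'|\le4\delta\}$ and
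\[
A=\big\{a\in\Gamma:\ \|m-a\|^2>t'-t+\theta/2\ \text{ for all }m\in S'_t(\theta/2)\big\}.
\]
This set depends only on $G'$. Denoting by $\bE''$ the expectation given $G'$, we claim that w.o.p.
\begin{equation}\label{eq:claim}
\bE''\max_A\cF\le F-s^2.
\end{equation}
The claim implies the proposition. Indeed, by concentration in $G''$ it gives $\max_A\cF\le F-s^2/2$ w.o.p. If $m'\in S_{t'}(\theta')$, then a nearest point $a$ of $\Gamma_\delta$ lies in $\Gamma$ and has $\cF(a)\ge F-\theta'-o_\delta(1)>F-s^2/2$. So $a\notin A$, and the resulting $m\in S_t'(\theta/2)\subset S_t(\theta)$ has the required property.

To prove \eqref{eq:claim}, we apply Lemma \ref{lm:guerra} conditionally on $G'$, with $t_0=0$, $t_k=t'$, $\cH=H''$ and
\[
w(a)=\sqrt{1-r}\,H'(a)+\ip ha-\ip1{\Phi^*(t',a)}.
\]
As $\hat\gamma$ we take a step approximation of $\gamma$ plus $s1_{[t,t')}$. In particular, there is an index $j$ with $t_j=t$ and $\gamma_{j+1}-\gamma_j\ge s$.

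We first bound $g(0)$. It increases if $A$ is replaced by $\Gamma$, and it then becomes a Lipschitz function of $G'$. The mean of this function is the value at $\xi=1-r$ of the interpolation on $\Gamma$ that uses the whole disorder. By Lemma \ref{lm:guerra}, this is at most the value of that interpolation at $\xi=0$, up to $O(B\delta)$, and so at most $\Phi_s(0,h)+o_\delta(1)$. The integral in \eqref{eq:var} vanishes by \eqref{eq:contact}. Thus, w.o.p.,
\begin{equation}\label{eq:g0}
g(0)\le F+o(s)+o_\delta(1),
\end{equation}
where $o(s)$ does not depend on $\delta$.

Fix $G'$ such that $\|G'\|_{\rm op}\le3$, \eqref{eq:g0} holds, and Lemma \ref{lm:band} a) holds for $\cF'$ with accuracy $\theta/4$. Suppose that \eqref{eq:claim} fails. Then $g(1)\ge F-s^2-o_\delta(1)$. By Lemma \ref{lm:guerra}, there is $\xi$ for which
\begin{equation}\label{eq:rem}
\bE''\iint(\ip a{a'}-t)^2d\rho_jd\rho_j\le\frac4{rs}\big(s^2+o(s)+o_\delta(1)\big).
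\end{equation}
For fixed $r$, the right side can be made arbitrarily small.

The exponent in $V_k(z_k)$, divided by $BN$, differs from $\cF'(a)$ by at most
\[
C\sqrt r\,(1+\|G''\|_{\rm op}+\|z_k\|)+o_\delta(1),
\]
and its Gibbs average is within $o_\delta(1)$ of its maximum over $A$. Since \eqref{eq:claim} fails, we also have $\max_A\cF'\ge F-s^2-C\sqrt r$. Using $\bE''\|z_k\|\le C$, we obtain
\[
\bE''\int\cF'\,d\rho_j\ge F-C\sqrt r.
\]
As $\cF'$ is bounded, Markov's inequality and \eqref{eq:rem} yield a realization $\rho$ of $\rho_j$ such that $\int\cF'd\rho\ge F-2C\sqrt r$ and $\iint(\ip a{a'}-t)^2d\rho\,d\rho$ is as small as we like. By \eqref{eq:D} and Lemma \ref{lm:band} a), $m_\rho\in S'_t(\theta/2)$. Moreover,
\[
\int\|a-m_\rho\|^2d\rho=\int\|a\|^2d\rho-\|m_\rho\|^2\le t'-t+\theta/2.
\]
Since $\rho$ is supported on $A$, this contradicts the definition of $A$.
\end{proof}

It remains to find the ancestor at the smallest radius.

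\begin{lemma}\label{lm:root}
For every $\eta'>0$, there are $\theta>0$ and a point $m^\circ\in\cQ$, computable from $G$ in polynomial time, such that w.o.p.\ all of $S_{q_-}(\theta)$ lies within distance $\eta'$ of $m^\circ$.
\end{lemma}
\begin{proof}
If $h=0$, take $m^\circ=0$. Otherwise let $q=q_->0$ and $\chi=\Phi'(q,\cdot)$. Since $\gamma=0$ on $[0,q)$, we have $F=E\,\Phi(q,h+\sqrt qZ)$. For $|u|\le q$, let $(z,z')$ be a centered Gaussian pair whose covariance matrix $Q$ has diagonal entries $q$ and off-diagonal entries $u$. Set $\psi(u)=E\chi(h+z)\chi(h+z')$. Then $\psi(q)=q$, and for $|u|<q$,
\[
\psi'(u)=E\chi'(h+z)\chi'(h+z')<f'(q)\le1,
\]
because $\chi'$ is not constant. Thus $u<\psi(u)\le q$ on $[-q,q)$.

We first show that $S_q(\theta)$ has small diameter. Consider pairs $(a,a')\in\Gamma_\delta^2$ with Gram matrix $Q+O(\delta)$. We compare $H(a)+H(a')$ with $\ip za+\ip{z'}{a'}$, where now the coordinates of $(z,z')$ are independent copies of the pair above. For two such pairs with matrix of mutual overlaps $R$, the squared increments of these processes are $(|Q|^2-|R|^2)/N$ and $2(|Q|^2-\operatorname{tr}QR)/N$, up to $O(\delta/N)$. Here $|\cdot|$ is the Frobenius norm. The second expression exceeds the first by $|Q-R|^2/N$. The Sudakov-Fernique interpolation, with $B=\delta^{-1/2}$ as above, therefore bounds $\bE\max(\cF(a)+\cF(a'))$ by
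\[
E\max\Big(\ip{h+z}a+\ip{h+z'}{a'}-\ip1{\Phi^*(q,a)+\Phi^*(q,a')}\Big)+o_\delta(1).
\]
The expression in brackets is strongly concave, because $\Phi''(q,\cdot)$ is bounded. Its unconstrained maximizer $(\chi(h+z),\chi(h+z'))$ has overlap tending to $\psi(u)$, and its maximum tends to $2F$. The bound is thus at most $2F-c(\psi(u)-u)^2+o_\delta(1)$. Concentration and a union bound over a finite grid of $u$ show that, for small $\theta$, the diameter of $S_q(\theta)$ is at most $\eta'$ w.o.p.

Next we produce a point of $S_q(\theta)$ by Bolthausen's iteration. With $\kappa=E\chi'(h+\sqrt qZ)$, $m^{(-1)}=0$ and $m^{(0)}=\sqrt q$, let
\[
x^{(k+1)}=Gm^{(k)}-\kappa m^{(k-1)},\qquad m^{(k+1)}=\chi(h+x^{(k+1)}).
\]
By state evolution \cite{Bolt1,JM}, the empirical law of $(x^{(k)},x^{(k+1)})$ converges in probability, in the quadratic Wasserstein distance, to a centered Gaussian law with variances $q$ and covariance $\alpha_k$. Here $\alpha_k=\lim\ip{m^{(k-1)}}{m^{(k)}}$ satisfies $\alpha_{k+1}=\psi(\alpha_k)$, so $\alpha_k\to q$. It follows that $\|m^{(k)}\|^2\to q$ and
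\begin{align*}
H(m^{(k)})&=\tfrac12\ip{m^{(k)}}{x^{(k+1)}+\kappa m^{(k-1)}}\to\kappa\alpha_k,\\
\ip h{m^{(k)}}-\ip1{\Phi^*(q,m^{(k)})}&=\ip1{\Phi(q,h+x^{(k)})}-\ip{x^{(k)}}{m^{(k)}}\to F-\kappa q.
\end{align*}
For large fixed $k$, we get $m^{(k)}\in S_q(\theta/2)$ with probability tending to one. Since $m^{(k)}$ is Lipschitz in $G$ on $\{\|G\|_{\rm op}\le3\}$, Gaussian isoperimetry gives $m^{(k)}\in S_q(\theta)$ w.o.p. We take $m^\circ=m^{(k)}$.
\end{proof}

\section{Following the TAP Solutions}\label{sec:follow}

We first show that the linearized TAP equations have few soft directions, wherever they are linearized. In the next two lemmas, $K\ge1$ is fixed and constants depend only on $K$.

\begin{lemma}\label{lm:wegner}
For each $s\in(0,1/4)$, w.o.p.\ the following holds. For all $|\kappa|\le K$ and all diagonal matrices $\mathsf D$ with entries in $[0,K]$, the matrix $1-\mathsf D(G-\kappa)$ has at most $CsN$ singular values in $[0,s]$.
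\end{lemma}
\begin{proof}
Up to replacing $s$ by $2s$, it suffices to consider $(\mathsf D,\kappa)$ in a net of size $(C/s)^{N+1}$ in which $\mathsf D$ is invertible. Suppose that $\|v-(G-\kappa)\mathsf Dv\|\le2s\|v\|$ on a subspace of dimension $d$. On this subspace $\|v\|\le2(3+K)\|\mathsf Dv\|$. Hence $G-\kappa-\mathsf D^{-1}$ has at least $d$ eigenvalues in $[-s',s']$, where $s'=4(3+K)s$.

For every deterministic symmetric matrix $\mathsf E$, the expected number of eigenvalues of $G-\mathsf E$ in an interval $I$ is at most $CN|I|$ \cite{APSSS}. Let $\phi$ be a $1/s'$-Lipschitz function with $1_{[-s',s']}\le\phi\le1_{[-2s',2s']}$. Then $\operatorname{tr}\phi(G-\mathsf E)$ is $\sqrt N/s'$-Lipschitz in the Frobenius norm, so it exceeds $C'sN$ with probability at most $e^{-cs^4N^2}$. A union bound over the net finishes the proof.
\end{proof}

\begin{lemma}\label{lm:decode}
Let $\chi\in C^2(\bR)$ with $0\le\chi'\le K$ and $|\chi''|\le K$. For $|\kappa|\le K$ and $v\in\bR^N$, set
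\[
\Psi(m)=m-\chi\big((G-\kappa)m+v\big).
\]
Let $\eta\le\eta_0(K)$, and assume $\|G\|_{\rm op}\le3$ and the conclusion of Lemma \ref{lm:wegner} for $s=\eta^{1/4}$. Given $m_0\in\bR^N$, one can compute in time $\exp(C\eta^{1/4}N)$ a list of points such that every $m$ with $\|m-m_0\|\le\eta$ and $\|\Psi(m)\|\le\eta^{3/2}$ is within $\eta/2$ of the list.
\end{lemma}
\begin{proof}
Put $\Delta=m-m_0$, $x=(G-\kappa)m_0+v$, $y=(G-\kappa)\Delta$ and $J=1-\operatorname{diag}(\chi'(x))(G-\kappa)$. Then
\[
J\Delta=\Psi(m)-\Psi(m_0)+e,\qquad e=\chi(x+y)-\chi(x)-\chi'(x)y,
\]
and $|e_i|\le K\min(|y_i|,y_i^2)$. Let $I=\{i:|y_i|>\sqrt\eta\}$, and let $e_I$ be the restriction of $e$ to $I$. Since $\|y\|\le C\eta$, we have
\[
|I|\le C\eta N,\qquad\|e_I\|\le C\eta,\qquad\|e-e_I\|\le C\eta^{3/2}.
\]
Let $P$ project onto the right singular vectors of $J$ with singular values at most $s$. Let $J^+$ be the pseudoinverse of $J(1-P)$, so that $J^+J=1-P$ and $\|J^+\|_{\rm op}\le1/s$. Then
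\begin{equation}\label{eq:newton}
\big\|\Delta-P\Delta-J^+\big(e_I-\Psi(m_0)\big)\big\|\le C\eta^{5/4}.
\end{equation}
The matrices $P,J^+$ and the vector $\Psi(m_0)$ are computable from $m_0$. The unknown quantities are $P\Delta$, $I$ and $e_I$, and we enumerate them using lattice nets. The range of $P$ has dimension at most $CsN$, so there are $C^{CsN}$ possibilities for $P\Delta$ up to an error $\eta/8$. There are $\exp(C\eta\log(1/\eta)N)$ possibilities for $I$, and $(C/s)^{C\eta N}$ for $e_I$ up to an error $s\eta/8$. By \eqref{eq:newton}, the correct choice determines $m$ up to $\eta/4+C\eta^{5/4}\le\eta/2$.
\end{proof}

The following proposition describes one step of our algorithms. It is essential that $\eta$ does not depend on the accuracy $\eta'$ or on the size of the output.

\begin{prop}\label{prop:step}
For $T<1$ and $\eps>0$, there is $\eta>0$ with the following property. For all $t\in[0,T]$, $\eps'\in(0,\eps]$ and $\eta',K'>0$, there are $\theta>0$ and a deterministic procedure with running time $e^{4\eps N}$. It takes $G$, a vector $z$ and a nonempty list $\cL\subset\cQ$ of size at most $e^{\eps N}$, and it returns a nonempty list $\cL'\subset\cQ$ of size at most $e^{\eps'N}$. W.o.p., for all such $\cL$, all $\theta$-regular $(z,\ell)$ with $\|z\|\le K'$, and all $m\in\cQ$,
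\[
\cF(m)+\ip zm\ge\ell-\theta,\quad|\|m\|^2-t|\le\theta,\quad\dist(m,\cL)\le\eta\quad\Longrightarrow\quad\dist(m,\cL')\le\eta'.
\]
\end{prop}
\begin{proof}
Write $\cF_z=\cF+\ip z\cdot$, and let $m$ satisfy the hypotheses. By \eqref{eq:reg} with $s=0$, we have $\max\cF_z\le\ell+\theta$.

\emph{Step 1: TAP equations.} Let $u=\|m\|^2$, which is at most $(1+T)/2$ for small $\theta$. There is $K=K(T)$ such that $\Phi''(u,\cdot)\le K$ and $|\Phi^*(u,\cdot)-\Phi^*(u',\cdot)|\le K|u-u'|/2$ for all $u'\in[0,1]$. Comparing $\cF_z(m+\Delta)$ with $\cF_z(m)$ gives, whenever $m+\Delta\in\cQ$,
\[
\min_{|\kappa|\le K}\Big\{\ip{(G-\kappa)m+h+z}\Delta-\ip1{\Phi^*(u,m+\Delta)-\Phi^*(u,m)}-C\|\Delta\|^2\Big\}\le2\theta.
\]
The bracket is concave in $\Delta$ and linear in $\kappa$. By the minimax theorem, a single $\kappa$ works for all $\Delta$. Let $m_*=\Phi'(u,(G-\kappa)m+h+z)$ and $\Delta=\lambda(m_*-m)$ with $\lambda\in(0,1)$. Since $\Phi^*(u,\cdot)$ is $1/K$-strongly convex, the bracket is at least $(\lambda/(2K)-C\lambda^2)\|m_*-m\|^2$. A small fixed $\lambda$ gives $\|m-m_*\|\le C\sqrt\theta$. As $\Phi'$ is Lipschitz in time,
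\begin{equation}\label{eq:tap}
\big\|m-\Phi'\big(t,(G-\kappa)m+h+z\big)\big\|\le C\sqrt\theta.
\end{equation}

\emph{Step 2: search.} Enlarge $K=K(T)$ so that Lemma \ref{lm:decode} applies to $\chi=\Phi'(t,\cdot)$. Let $\eta''=2^{-n}\eta$, with $n$ chosen below. For each point of $\cL$ and each $\kappa$ in a fine grid of $[-K,K]$, we apply Lemma \ref{lm:decode} with $v=h+z$, successively at the radii $\eta,\eta/2,\dots,2\eta''$, each time to all points of the previous output. We project the resulting candidates onto $\cQ$. Their number is at most
\[
C(\eta'')\,|\cL|\exp\Big(CN\sum_{j\ge0}(2^{-j}\eta)^{1/4}\Big).
\]
We fix $\eta=\eta(T,\eps)$ so that this is at most $|\cL|e^{\eps N}$ for large $N$, whatever the value of $n$. By \eqref{eq:tap}, if $\theta$ and the mesh of the grid are small in terms of $\eta''$, then some candidate $\hat m$ is within $\eta''$ of $m$.

\emph{Step 3: pruning.} We keep the candidates whose value of $\cF_z$ is within $\theta_1$ of the best one. From these we greedily select a maximal $\eta'/2$-separated subset $\cL'$, stopping early if its size would exceed $e^{\eps'N}$.

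Given $\theta_1$, choose $\eta''\le\eta'/2$ so small that $|\cF_z(\hat m)-\cF_z(m)|\le\theta_1/3$, and then choose $\theta\le\theta_1/3$. With these choices $\hat m$ is kept, and all kept candidates have $\cF_z\ge\ell-2\theta_1$. Taking $s=\sqrt{\theta_1}$ in \eqref{eq:reg} and using Sudakov's minoration, we get
\[
c\,\eta'\sqrt{N^{-1}\log|\cL'|}\le E\max_{a\in\cL'}\ip Za\le(K_0+3)\sqrt{\theta_1}.
\]
If $\theta_1$ is small in terms of $\eps'$ and $\eta'$, then $|\cL'|\le e^{\eps'N/2}$, so the selection does not stop early. Hence $\hat m$ is within $\eta'/2$ of $\cL'$, and $m$ is within $\eta'$.
\end{proof}

\begin{prop}\label{prop:list}
Let $T\in[q_-,q_+]$ with $T<1$, and let $\eps,\eta'>0$. There are $\theta>0$ and a deterministic algorithm with running time $e^{5\eps N}$ that returns a nonempty list of at most $e^{\eps N}$ points of $\cQ$, such that w.o.p.\ all of $S_T(\theta)$ lies within $\eta'$ of the list.
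\end{prop}
\begin{proof}
Take $\eta$ from Proposition \ref{prop:step}. We may assume $\eta'\le\eta/2$. Choose $q_-=t_0<\dots<t_n=T$ with increments at most $\eta^2/8$. We construct lists $\cL_j$ and numbers $\theta_j\le\eta^2/8$ such that w.o.p.\ $S_{t_j}(\theta_j)$ lies within $\eta'$ of $\cL_j$. For $j=0$, this is Lemma \ref{lm:root}.

Given $\theta_j$, Proposition \ref{prop:anc} provides $\theta_{j+1}$ such that $S_{t_{j+1}}(\theta_{j+1})$ lies within $\eta/2$ of $S_{t_j}(\theta_j)$, and hence within $\eta$ of $\cL_j$. After decreasing $\theta_{j+1}$ if necessary, Lemma \ref{lm:reg} allows us to apply Proposition \ref{prop:step} with $(z,\ell)=(0,F)$, $t=t_{j+1}$ and $\eps'=\eps$. This produces $\cL_{j+1}$. The number of steps does not depend on $N$.
\end{proof}

\section{Proof of Theorem \ref{thm:gs}}\label{sec:gs}

\begin{proof}[Proof of Theorem \ref{thm:gs}]
Let $\beta=\infty$. Choose $T\in(q_-,1)$ so close to $1$ that Hamming balls of radius $6(1-T)N$ contain at most $e^{\eps N}$ points. Let $\cL$ and $\theta_0\le1-T$ be given by Proposition \ref{prop:list} with $\eta'=\sqrt{1-T}$. Let $\theta'$ be given by Proposition \ref{prop:anc} for $t=T$, $t'=1$ and accuracy $\theta_0$, and set $\theta=\theta'/2$.

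By Lemma \ref{lm:zero} and concentration, w.o.p.\ every $\sigma$ with $\cE(\sigma)\ge\max\cE-\theta$ belongs to $S_1(\theta')$. It is then within $\sqrt{2(1-T)}$ of $S_T(\theta_0)$, so $\|\sigma-\hat m\|^2\le6(1-T)$ for some $\hat m\in\cL$. Each coordinate at which $\sigma$ differs from $\operatorname{sgn}\hat m$ contributes at least $1/N$ to $\|\sigma-\hat m\|^2$. Thus $\sigma$ lies in the Hamming ball of radius $6(1-T)N$ around $\operatorname{sgn}\hat m$.

The algorithm evaluates $\cE$ on all these balls and returns the configurations within $\theta$ of the best value. The total time is at most $e^{6\eps N}$, and $\eps$ was arbitrary.
\end{proof}

\section{Proof of Theorem \ref{thm:gibbs}}\label{sec:gibbs}

Let $\beta<\infty$. For $t\ge q_+$ we have $\Phi'(t,x)=\tanh\beta x$ and $dX_t=\beta\tanh(\beta X_t)dt+dW_t$. We use these formulas to extend $X$ and $f$ to all $t>1$. The next lemma excludes a discontinuity in the localization process. Its proof adapts the case distinction of \cite{Lop1} and a Brownian bridge comparison from \cite{Lop3}.

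\begin{lemma}\label{lm:top}
We have $f'(t)<1$ for all $t>q_+$. Consequently, for each $\tau\ge0$ the equation $f(u+\tau)=u$ has a unique solution $u=q(\tau)$ in $[q_+,1]$. This solution is continuous and nondecreasing in $\tau$, with $q(0)=q_+$ and $q(\tau)<1$.
\end{lemma}
\begin{proof}
With $S=\sech^2(\beta X_t)$, It\^o's formula gives $f'=\beta^2ES^2$ and $f''=\beta^4E(4S^2-6S^3)$ for $t>q_+$.

Suppose first that $h>\beta q_+$, so that $q_+>0$. The drift of $X$ points away from the origin, so $|X_{q_+}|$ stochastically dominates $|h+W_{q_+}|$, and hence $|\beta q_++W_{q_+}|$. With $s=\beta^2q_+$, we obtain
\[
1-q_+\le E\sech^2(s+\sqrt sZ)\le\frac1{1+s}.
\]
The last step compares the optimal and the best linear estimator of a uniform sign in a Gaussian channel. Thus $\beta^2(1-q_+)\le1$, and $f'(t)<\beta^2ES=\beta^2(1-f(t))\le1$.

Now suppose that $h\le\beta q_+$. By Girsanov's theorem and \eqref{eq:pde}, the density $p$ of $|X_t|$ is proportional to
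\[
\cosh(\beta x)\,e^{-x^2/(2t)}\cosh(hx/t)\;E\Big[\exp\Big(-\int_{[0,t]}\Phi(u,|h+W_u|)\,d\gamma(u)\Big)\,\Big|\,|h+W_t|=x\Big],
\]
where $d\gamma$ is $\beta$ times the Parisi measure. The kernel of reflected Brownian motion is totally positive of order two, so its bridges increase stochastically with the endpoint. As $\Phi(u,\cdot)$ increases on $[0,\infty)$, the conditional expectation is nonincreasing in $x$. Since $h/t\le\beta$, it follows that $p(x)/\cosh^2\beta x$ is strictly decreasing. The function $4\sech^2\beta x-6\sech^4\beta x$ has integral zero on $[0,\infty)$ and changes sign once, from negative to positive. Hence $f''(t)<0$, and $f'(t)<f'(q_+)\le1$.

Finally, $f(u+\tau)-u$ is strictly decreasing in $u\in[q_+,1]$, nonnegative at $q_+$ and negative at $1$. It is also continuous and nondecreasing in $\tau$. This gives the remaining claims.
\end{proof}

Draw $\sigma$ from $\mu_N$ and set $Y_\tau=\beta\tau\sigma+W_\tau\in\bR^N$. We denote by $\mathbf P$ the joint law of $(\sigma,Y)$ given $G$. Let
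\[
M(z)=\frac1{\beta N}\log\sum_\sigma e^{\beta N(\cE(\sigma)+\ip z\sigma)}.
\]
The conditional law $\rho_\tau$ of $\sigma$ given $(Y_u)_{u\le\tau}$ is the Gibbs measure with additional field $Y_\tau$. We write $m_\tau$ for its mean, which is a martingale in $\tau$. The law of $Y_\tau$ has density $\exp\beta N(M(z)-M(0)-\beta\tau/2)$ with respect to that of $\sqrt\tau Z$. Below, convergence in probability refers to the joint law of $(G,\sigma,Y)$.

\begin{lemma}\label{lm:post}
Let $\tau,\theta>0$. With probability tending to one, $(Y_\tau,M(Y_\tau))$ is $\theta$-regular and
\begin{equation}\label{eq:post}
\cF(m_\tau)+\ip{Y_\tau}{m_\tau}\ge M(Y_\tau)-\theta.
\end{equation}
Moreover, $\|m_\tau\|^2\to q(\tau)$ and, for $\tau'>\tau$, $\|m_{\tau'}-m_\tau\|^2\to q(\tau')-q(\tau)$ in probability.
\end{lemma}
\begin{proof}
For a closed interval $I\subset[0,1]$, let $M_I(z)$ be the maximum of $\cF(m)+\ip zm$ over $m\in\cQ$ with $\|m\|^2\in I$. We claim that
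\begin{equation}\label{eq:ann}
\limsup_{N\to\infty}\bE\frac1{\beta N}\log E\,e^{\beta NM_I(\sqrt\tau Z)}\le F+\frac{\beta\tau}2,
\end{equation}
with strict inequality if $q(\tau)\notin I$.

By compactness and concentration, it suffices to consider a thin shell around a fixed radius $u\in I$. On the shell we may add $\lambda(\|m\|^2-u)$ to $\cF$, at an error that vanishes with its width. We use Lemma \ref{lm:guerra} on $[0,u]$, with one additional last level at which $\sqrt\tau Z$ is integrated out with exponent $\beta$. Since $\hat\gamma\le\beta\le B$, the exponents are still ordered and the remainder still has a sign. The resulting bound is the value at $(0,h)$ of the solution of \eqref{eq:pde} on $[0,u]$ with terminal condition
\[
\frac1\beta\log E\,e^{\beta\phi_\lambda(x+\sqrt\tau Z)},\qquad\phi_\lambda(x)=\max_{|a|\le1}\big(ax-\Phi^*(u,a)+\lambda(a^2-u)\big).
\]
Note that $\phi_0=\Phi(u,\cdot)$. It\^o's formula for the diffusion started from $(u,x)$ gives
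\[
\Phi''(u,x)+\beta\Phi'(u,x)^2=\beta-\int_u^1(\beta-\gamma(t))\,E\,\Phi''(t,X_t)^2dt.
\]
If $u<q_+$, this shows $(e^{\beta\phi_0})''<\beta^2e^{\beta\phi_0}$. The terminal condition for $\lambda=0$ is then strictly smaller than $\Phi(u,\cdot)+\beta\tau/2$, and the bound is strictly smaller than $F+\beta\tau/2$.

If $u\ge q_+$, the bound equals $F+\beta\tau/2$ at $\lambda=0$. By strong convexity of $\Phi^*(u,\cdot)$,
\[
\phi_\lambda(x)=\phi_0(x)+\lambda(\tanh^2\beta x-u)+O(\lambda^2).
\]
The derivative of the bound at $\lambda=0$ is therefore $E\tanh^2(\beta X_{u+\tau})-u=f(u+\tau)-u$. It is nonzero unless $u=q(\tau)$. This proves the claim.

By the formula for the density of $Y_\tau$, the $\mathbf P$-expectation of $\exp\beta N(M_I(Y_\tau)-M(Y_\tau))$ equals $E\exp\beta N(M_I(\sqrt\tau Z)-M(0)-\beta\tau/2)$. We combine this with \eqref{eq:ann}, concentration in $G$, $M(0)\to F$ and Markov's inequality. If $q(\tau)\notin I$, we find $c_I>0$ such that
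\begin{equation}\label{eq:gap}
M_I(Y_\tau)\le M(Y_\tau)-c_I
\end{equation}
with probability tending to one. The same argument with $I=[0,1]$, Jensen's inequality and \eqref{eq:ann} for the variance $\tau+s^2$ gives
\[
E\,M_{[0,1]}(Y_\tau+sZ)\le M(Y_\tau)+\beta s^2/2+\theta/2
\]
with probability tending to one. Using a finite grid of $s$, we obtain regularity.

The martingale $m_\tau$ satisfies $dm_\tau=\beta\Cov(\rho_\tau)\,d\widetilde W_\tau$, where $\widetilde W_\tau=Y_\tau-\beta\int_0^\tau m_udu$ is a Brownian motion. Since $\|m_\tau\|\le1$, it follows that $\int_0^\infty\bE D(\rho_\tau)\,d\tau\le1/(\beta^2N)$. Any sequence of values of $N$ thus has a subsequence along which $\bE D(\rho_\tau)\to0$ for almost every $\tau$. For such $\tau$, Lemma \ref{lm:band} b) gives \eqref{eq:post}. Then \eqref{eq:gap} gives $\|m_\tau\|^2\to q(\tau)$, and \eqref{eq:D} gives $\ip\sigma{m_\tau}\to q(\tau)$.

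An arbitrary $\tau>0$ lies between two such times $\tau_1<\tau_2$, and
\[
\bE\|m_{\tau_2}-m_\tau\|^2\le\bE\|m_{\tau_2}\|^2-\bE\|m_{\tau_1}\|^2\to q(\tau_2)-q(\tau_1).
\]
Letting $\tau_1,\tau_2\to\tau$ and using the continuity of $q$, $\cF$ and $M$ extends the three conclusions to $\tau$. As the original sequence was arbitrary, they hold as $N\to\infty$. Finally, $\ip{m_{\tau'}}{m_\tau}$ is a conditional expectation of $\ip\sigma{m_\tau}$, so it also tends to $q(\tau)$. This proves the last claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gibbs}]
We construct a law $\mathbf Q$ that can be sampled in subexponential time and for which $d\mathbf P/d\mathbf Q$ is subexponential with high $\mathbf P$-probability.

Choose $\tau_*$ so large that $E\log(1+e^{-2\beta(\beta\tau_*+\sqrt{\tau_*}Z)})<\eps$. Let $\eta$ be given by Proposition \ref{prop:step} for $T=q(\tau_*)$. Choose $0=\tau_0<\dots<\tau_n=\tau_*$ and $\eta'\le\eta/2$ such that
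\[
\beta^2\tau_1\le\eps,\qquad q(\tau_{j+1})-q(\tau_j)\le\min\Big(\frac{\eta^2}8,\frac\eps{\beta^2\tau_*}\Big),\qquad(\eta')^2\le\frac\eps{\beta^2\tau_*}.
\]
Let $\cL_0$ be the list of Proposition \ref{prop:list} for the radius $q_+$. For $1\le j<n$, let $\cL_j$ be the output of Proposition \ref{prop:step} for the list $\cL_{j-1}$, with $z=Y_{\tau_j}$, $t=q(\tau_j)$, $\eps'=\eps/n$ and $K'=\beta\tau_*+2\sqrt{\tau_*}$.

We claim that, with probability tending to one,
\begin{equation}\label{eq:track}
\dist(m_{\tau_j},\cL_j)\le\eta'\qquad\text{for }1\le j<n.
\end{equation}
For an auxiliary time $\tau\in(0,\tau_1)$, we have $\|Y_\tau\|\le\beta\tau+2\sqrt\tau$ with probability tending to one. If $\tau$ is small, Lemma \ref{lm:post} therefore places $m_\tau$ in the set $S_{q_+}(\theta)$ covered by $\cL_0$. By the same lemma, consecutive terms of $m_\tau,m_{\tau_1},\dots,m_{\tau_{n-1}}$ are at distance at most $\eta/2$, and $m_{\tau_j}$ satisfies the other hypotheses of Proposition \ref{prop:step} with $\ell=M(Y_{\tau_j})$. Thus \eqref{eq:track} follows by induction.

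Under $\mathbf Q$, the process $Y$ is a Brownian motion on $[0,\tau_1]$. On $[\tau_j,\tau_{j+1}]$, $j\ge1$, it is a Brownian motion with constant drift $\beta\hat m$, where $\hat m$ is drawn uniformly from $\cL_j$. Finally, $\sigma$ is drawn from
\[
\pi(\sigma|Y)=\prod_{i=1}^N\frac{e^{\beta Y_{\tau_*,i}\sigma_i}}{2\cosh\beta Y_{\tau_*,i}}.
\]
The density of $Y$ with respect to Wiener measure is
\[
p(Y)=\prod_{j=1}^{n-1}\frac1{|\cL_j|}\sum_{\hat m\in\cL_j}\exp\Big(\beta N\ip{\hat m}{Y_{\tau_{j+1}}-Y_{\tau_j}}-\frac{\beta^2N}2(\tau_{j+1}-\tau_j)\|\hat m\|^2\Big).
\]
On the time interval $[0,\tau_*]$ we thus have $d\mathbf P/d\mathbf Q=w/Z_N$, where
\[
w=\frac{\exp\big(\beta N\cE(\sigma)+\beta N\ip\sigma{Y_{\tau_*}}-\beta^2N\tau_*/2\big)}{p(Y)\,\pi(\sigma|Y)}.
\]
Only the values of $Y$ at the times $\tau_j$ enter. Hence a sample of $(\sigma,w)$ under $\mathbf Q$ can be generated in time $e^{6\eps N}$.

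For $\tau\in[\tau_j,\tau_{j+1})$ with $j\ge1$, let $\hat m_\tau$ be a point of $\cL_j$ nearest to $m_{\tau_j}$, and let $\hat m_\tau=0$ for $\tau<\tau_1$. We keep only these terms in $p(Y)$ and use $\rho_{\tau_*}(\sigma)\le1$. By Girsanov's theorem, under $\mathbf P$,
\begin{align*}
\log\frac{d\mathbf P}{d\mathbf Q}\le{}&\sum_{j=1}^{n-1}\log|\cL_j|+\beta N\int_0^{\tau_*}\ip{m_\tau-\hat m_\tau}{d\widetilde W_\tau}\\
&+\frac{\beta^2N}2\int_0^{\tau_*}\|m_\tau-\hat m_\tau\|^2d\tau-\log\pi(\sigma|Y).
\end{align*}
The first term is at most $\eps N$, and the second has variance $O(N)$. By Lemma \ref{lm:post}, bounded convergence and \eqref{eq:track}, the third is at most $(5\eps/2+o(1))N$ in probability. By the law of large numbers and the choice of $\tau_*$, the last term is at most $\eps N$ with probability tending to one. Therefore
\[
\delta_N:=\mathbf P\big(w/Z_N>e^{5\eps N}\big)\qquad\text{satisfies}\qquad\bE\delta_N\to0.
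\]

We conclude by importance sampling, as in \cite{CD}. Draw $L=\lceil e^{6\eps N}\rceil$ independent samples $(\sigma^l,w_l)$ under $\mathbf Q$. Return $\widehat Z_N=L^{-1}\sum_lw_l$, and return $\sigma^l$ with probability proportional to $w_l$. Truncating $w/Z_N$ at $e^{5\eps N}$ and bounding the variance of the truncated part gives
\[
\bE\big|\widehat Z_N/Z_N-1\big|\le2\bE\delta_N+e^{-\eps N/2}\to0.
\]
For every set $A$ of configurations, $(LZ_N)^{-1}\sum_lw_l1_A(\sigma^l)$ has conditional mean $\mu_N(A)$ given $G$. It differs from $\sum_lw_l1_A(\sigma^l)/\sum_lw_l$, whose conditional mean is $\widehat\mu_N(A)$, by at most $|\widehat Z_N/Z_N-1|$. Hence $\bE\,d_{\rm TV}(\widehat\mu_N,\mu_N)\to0$ as well. The total running time is at most $e^{13\eps N}$, and $\eps$ was arbitrary.
\end{proof}

\end{document}
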